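\documentclass{amsart}

\usepackage{amssymb, amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dd}{\mathrm{d}}

\title[Generic neck pinches and their rates]{Generic initial data and sharp rates for neck pinches along the Lagrangian mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study neck pinches along the graded Lagrangian mean curvature flow in a compact Calabi-Yau manifold of any dimension $n\geq 2$. If all singularities at the first singular time are neck pinches, then an arbitrarily small smooth Hamiltonian perturbation of the initial condition leads to a single nondegenerate neck pinch, and this property is open. We also show that the tangent flow at a neck pinch is unique, and we find the exact asymptotic size of the neck at a nondegenerate one. No rationality assumption is made.
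\end{abstract}

\maketitle

\section{Introduction}
The conjectures of Thomas-Yau~\cite{TY02} and Joyce~\cite{Joyce} predict that the mean curvature flow breaks a suitable Lagrangian in a Calabi-Yau manifold $X$ into special Lagrangian pieces. By Neves~\cite{Neves13} singularities cannot be avoided in this process. The ones responsible for the breaking are the \emph{neck pinches}, where a tangent flow is a special Lagrangian union $P_1\cup P_2$ of two transverse planes. What is known about them depends on $n=\dim_{\mathbb C}X$.
\begin{itemize}
\item {\bf Surfaces}: for rational flows Lotay-Schulze-Sz\'ekelyhidi~\cite{LSSz} showed that the tangent flow is unique and that a Lawlor neck shrinks to a point. Sz\'ekelyhidi~\cite{Sz26} called a neck pinch \emph{nondegenerate} if, to leading order, the Lagrangian angle takes two different constant values on the two planes. His main theorem is that a flow with a neck pinch at time $T$ can be modified at a time $T'$ close to $T$ so as to develop a stable, nondegenerate one. Lotay-Oliveira~\cite{LO} proved that at a nondegenerate neck pinch the mean curvature blows up faster than $(T-t)^{-r}$ for every $r<1/2$.
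\item {\bf Higher dimensions}: a Lawlor neck appears along some blowup sequence, by Li-Sz\'ekelyhidi~\cite{LS} for exact flows in $\mathbb C^n$, and by Chang-Qiu-Zhang~\cite{CQZ} for rational ones. Stolarski-Su~\cite{SS} constructed noncompact symmetric examples with curvature of order $(T-t)^{-K/2}$, for integers $K\geq2$. To our knowledge neither the uniqueness of the tangent flow nor any genericity statement was known.
\end{itemize}

A flow that has been modified shortly before its singular time need not come from any initial condition near the original one. Our main result is that it suffices to perturb the initial condition, by an arbitrarily small amount in $C^\infty$, and that this works in all dimensions. For a function $h$ on $L_0$ we write $L^h_0$ for the graph of $dh$ in a Weinstein neighborhood of $L_0$.

\begin{thm}\label{thm:main}
Let $L_t$, for $t\in[0,T)$, be a closed, immersed, graded Lagrangian mean curvature flow in a compact Calabi-Yau manifold of dimension $n\geq2$. Suppose that all singularities at time $T$ are neck pinches, and let $(x_0,T)$ be one of them.
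\begin{itemize}
\item[(a)] There are $h\in C^\infty(L_0)$ and $s_0>0$ such that for each $s\in(0,s_0)$ the flow starting from $L_0^{sh}$ has exactly one singular point at its first singular time $T(s)<T$. This is a neck pinch, which tends to $(x_0,T)$ as $s\to0$. It is nondegenerate for all $s$ outside a relatively closed set of Hausdorff dimension at most $1/2$.
\item[(b)] If $(x_0,T)$ is the only singular point and is nondegenerate, then for all sufficiently small $h\in C^\infty(L_0)$ the flow starting from $L^h_0$ also has a single nondegenerate neck pinch at its first singular time.
\end{itemize}
\end{thm}

Thus, among the initial conditions in a Hamiltonian isotopy class whose first singularities are all neck pinches, those giving a single nondegenerate one form an open and dense set. The proof rests on a description of an arbitrary neck pinch. The Lawlor neck $N$ and the constant $\Phi$ below are explicit, and are defined in Section~\ref{sec:lawlor}.

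\begin{thm}\label{thm:rate}
At any neck pinch $(x_0,T)$ the tangent flow $P_1\cup P_2$ is unique, and there are $p(t)\to x_0$ and $\lambda(t)\to0$ such that $\lambda(t)^{-1}(L_t-p(t))\to N$ smoothly as $t\to T$. If the neck pinch is degenerate, then $\lambda(t)\leq C_\delta(T-t)^{1-\delta}$ for every $\delta>0$. If it is nondegenerate, then
\begin{align*}
\lambda(t)^2&=(1+o(1))\,8e^{-1-\gamma}\sin\varphi\,(T-t)\,e^{-\sqrt{2|\log(T-t)|}}, && n=2,\\
\lambda(t)&=(1+o(1))\sqrt{T-t}\left(\frac{2^{n+1}\Gamma(n/2)\,\Phi}{(n-2)|\log(T-t)|}\right)^{\frac1{n-2}}, && n\geq3.
\end{align*}
Here $\varphi$ is the angle between the planes and $\gamma$ is Euler's constant.
\end{thm}

The curvature near $x_0$ is asymptotic to $\lambda(t)^{-1}\sup_N|A|$, so this gives the exact blowup rate. The examples of \cite{SS} with $K=2$ indicate that the exponent in the degenerate case cannot be raised. The nondegenerate rates are those of a melting ball in the radial Stefan problem, see Herrero-Vel\'azquez~\cite{HV}, Had\v zi\'c-Rapha\"el~\cite{HR} and Zhang~\cite{Zhang}.

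Our last result extends \cite[Theorem 1]{Sz26} to all dimensions, without rationality, and shows that nondegenerate neck pinches exist in every dimension.

\begin{thm}\label{thm:late}
\begin{itemize}
\item[(a)] Let $(x_0,T)$ be a neck pinch, with no assumption on the other singular points. For any $r>0$ and any $T'<T$ close enough to $T$, there is a Hamiltonian deformation of $L_{T'}$, supported in $B_r(x_0)$, whose flow first becomes singular before time $T$, at a single nondegenerate neck pinch.
\item[(b)] For each $n\geq2$ the flat torus $\mathbb C^n/\mathbb Z[i]^n$ contains closed immersed Lagrangians, with arbitrarily small Lagrangian angle, whose flows first become singular at a single nondegenerate neck pinch.
\end{itemize}
\end{thm}

\begin{remark}
We do not know whether Theorem~\ref{thm:main}(a) holds when a singularity of some other type forms at the same time $T$, since a perturbation of $L_0$ might bring that singularity forward by more than the neck pinch. In this case we only have Theorem~\ref{thm:late}(a). For $n\geq3$ our results use the recent classification in \cite{LW,CQZ}, stated as Theorem~\ref{thm:class} below. For $n=2$ that classification is elementary.
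\end{remark}

Let us outline the arguments. The first difficulty is that the two planes might drift as we pass to smaller scales. We show that the drift at scale $r$ is controlled by the \emph{decrease} of the oscillation of the Lagrangian angle across that scale. This comes from the Harnack inequality and the fact that there are only two sheets. The decreases telescope, so every time slice stays close to the same planes until it becomes a Lawlor neck. The blowup argument here is of Allard-Almgren~\cite{AA} type, and the center of the neck is chosen as in \cite{LS}.

Next we show that a solution $v$ of the heat equation either decays almost linearly at the singular point, or separates the two sheets at all scales. Three annulus arguments of this kind are applied to the Lagrangian angle in \cite{Sz26,LO}. We follow the second alternative down to the neck, where $v$ becomes a multiple of the harmonic function that generates scaling. Deforming the flow by $v$ therefore changes the size of the neck monotonically. It follows that $T(s)$ is monotone, with infinite slope at degenerate parameters, and so these are rare. This last step is modeled on the generic regularity theory for the obstacle problem \cite{Mon,FRS}. To find $v$ we use backward uniqueness, as is done for hypersurfaces in \cite{Sz26b}.

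Section~\ref{sec:prelim} contains background material, and Section~\ref{sec:necks} describes the geometry of necks. In Section~\ref{sec:nondeg} we study the heat equation and nondegeneracy. Theorems~\ref{thm:main} and \ref{thm:late} are proved in Sections~\ref{sec:perturb} and \ref{sec:exist}, and the rates are computed in Section~\ref{sec:rate}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Lagrangians and the flow}
Let $(X,J,\omega,\Omega)$ be a compact Ricci-flat Calabi-Yau manifold. Our Lagrangians are closed, immersed and graded, so $\Omega|_L=e^{i\theta}dV$ for a real function $\theta$. Functions on $L$, and the connectedness of subsets of $L$, always refer to the domain of the immersion. We embed $X\subset\mathbb R^m$ isometrically. Balls, normal components and the second fundamental form $A$ refer to $\mathbb R^m$, while $H=J\nabla\theta$ is the mean curvature in $X$.

Along the flow $(\partial_t-\Delta)x=\nu$, where $\nu$ is a smooth function of the tangent plane. We call $v$ \emph{caloric} if $(\partial_t-\Delta)v=0$. The angle $\theta$ is caloric. For the $n$-dimensional backward heat kernel $\rho=\rho_{x_0,t_0}$, Huisken's formula~\cite{Hui} reads
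\begin{equation}\label{eq:mon}
\begin{gathered}
\frac{d}{dt}\int_{L_t}f\rho=\int_{L_t}(\partial_tf-\Delta f)\rho-\int_{L_t}f\mathcal D\rho,\\
\mathcal D=\Big|H-\frac\nu2+\frac{(x-x_0)^\perp}{2(t_0-t)}\Big|^2-\frac{|\nu|^2}4.
\end{gathered}
\end{equation}
It gives uniform bounds for the area ratios, and we fix one such bound for all flows under discussion. For a subsolution $f\geq0$ of the heat equation it also gives
\begin{equation}\label{eq:pointwise}
f(x,t)\leq e^{C(t-t')}\int_{L_{t'}}f\rho_{x,t},\qquad t'<t.
\end{equation}

We use the following standard results. By White~\cite{White}, if all Gaussian density ratios of a smooth flow in a parabolic ball of radius $r$ are close to $1$, then $|A|\leq C/r$ in the half ball. By pseudolocality~\cite{CY,INS}, if a time slice is a single graph of small slope with $|A|\leq1/r$ in a ball of radius $r$, then $|A|\leq C/r$ in a smaller ball for a time $cr^2$. Since $(\partial_t-\Delta)|A|^2\leq C(1+|A|^4)$, a curvature bound on a region persists for a definite time if the curvature stays bounded on its boundary. Finally, by Neves~\cite[Theorem A]{Neves07}, tangent flows are static unions of special Lagrangian cones.

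Let $L^h_t$ be the flow starting from $L^h_0$. Its first singular time $T(h)$ is lower semicontinuous in $h$. The normal variation of $L^{sh}_t$ with respect to $s$ is $J\nabla v^s$, where $v^s$ is the caloric function along $L^{sh}_t$ with initial value $h$. This is because the variation $J\nabla v$ changes $\theta$ by $\Delta v$.

\begin{definition}
A point $(x_0,T)$ near which the curvature is unbounded is a \emph{neck pinch} if there are $r_j\to0$ and $\theta_0\in\mathbb R$ such that $r_j^{-1}(L_{T-r_j^2}-x_0)$ converges with multiplicity one to a union $P=P_1\cup P_2$ of transverse planes, and $\int_{L_{T-r_j^2}}|\theta-\theta_0|^2\rho_{x_0,T}\to0$.
\end{definition}

For rational flows of surfaces the condition on $\theta$ is automatic, see \cite[Corollary 4.3]{NevesSurvey} and \cite{LSSz}. When working near one neck pinch we normalize $\theta_0=0$.

\subsection{Lawlor necks}\label{sec:lawlor}
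Suppose that in unitary coordinates $P_1=\mathbb R^n$ and $P_2=\mathrm{diag}(e^{i\varphi_1},\ldots,e^{i\varphi_n})\mathbb R^n$, where $\varphi_j\in(0,\pi)$ and $\sum\varphi_j=\pi$. For $a_j>0$ with $\prod a_j=1$, set
\[
\Pi(s)=\frac{\prod_j(1+a_js^2)-1}{s^2},\qquad \psi_j(s)=\int_{-\infty}^s\frac{a_j\,du}{(1+a_ju^2)\sqrt{\Pi(u)}}.
\]
There is a unique choice of the $a_j$ with $\psi_j(\infty)=\varphi_j$, and Lawlor's neck~\cite{Lawlor} is
\[
N=\Big\{\big(\xi_j\,e^{i\psi_j(s)}(a_j^{-1}+s^2)^{1/2}\big)_j\,:\,\xi\in S^{n-1},\ s\in\mathbb R\Big\}.
\]
It is an exact special Lagrangian asymptotic to $P$, it models the connect sum $P_1\#P_2$, and $N=-N$. For $n=2$ both orderings of the planes are allowed, giving two different necks. For $n\geq3$ at most one ordering is allowed.

Half of the Liouville form restricts to $N$ as $d\phi$, where $\phi=\frac12\int_0^s\Pi^{-1/2}$. So $\phi$ is harmonic, and
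\begin{equation}\label{eq:phi}
J\nabla\phi=-\tfrac12x^\perp.
\end{equation}
Let $G(r)=\frac12\log r$ if $n=2$, and $G(r)=-\frac{r^{2-n}}{2(n-2)}$ if $n\geq3$. Let $\sigma=-1$ on the $P_1$-end of $N$ and $\sigma=1$ on the $P_2$-end. Then
\begin{equation}\label{eq:phiexp}
\sigma\phi=\Phi+G(|x|)+O(|x|^{-n}),
\end{equation}
with the corresponding expansion for derivatives. For $n\geq3$ we have $\Phi=\frac12\int_0^\infty\Pi^{-1/2}$. For $n=2$ we have $\Pi=s^2+a_1+a_2$ and $\varphi_1=2\arctan a_1$, which gives $\Phi=\frac14\log(2\sin\varphi_1)$.

\begin{thm}[Li-Wang~\cite{LW}, Chang-Qiu-Zhang~\cite{CQZ}]\label{thm:class}
Let $S$ be a special Lagrangian integral current without boundary in $\mathbb C^n$, whose tangent cone at infinity is a multiplicity one transverse union $P_1\cup P_2$. Up to translation and scaling, $S$ is either $P_1\cup P_2$, or the neck $N$ for an allowed ordering of the planes, or (only if $n=2$) a non-exact surface congruent to $N$.
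\end{thm}

For $n\geq3$ this is \cite[Theorem 1.1]{LW} when one ordering is allowed, and \cite[Theorem 1.2]{CQZ} when neither is. For $n=2$, after a hyperk\"ahler rotation $S$ is an algebraic curve of degree two, and so a translate of $\{zw=c\}$.

\subsection{Compactness}
By a \emph{blowup sequence} we mean a sequence of flows, parabolically rescaled by factors tending to infinity about points tending to $x_0$, along which $\theta\to0$ locally uniformly. We identify $T_{x_0}X=\mathbb C^n$.

\begin{lemma}\label{lem:compact}
Given a blowup sequence defined for $t\in[a,0]$, along a subsequence all time slices converge, as currents and as measures, to the same special Lagrangian integral current $S$. Near the points where $S$ is smooth with multiplicity one, the convergence is smooth for $t\in(a,0]$.
\end{lemma}
\begin{proof}
Integrating $(\partial_t-\Delta)\theta^2=-2|H|^2$ against a cutoff function shows that $H\to0$ in $L^2_{loc}$ of spacetime. So the limit of the slices as currents is independent of $t$. Since $\mathrm{Re}\,\Omega=\cos\theta\,dV$, the limit is calibrated and no mass is lost. The last claim follows from White's theorem.
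\end{proof}

Given a center $(q,t_0)$, let $Q_r$ be the part of the flow in $\overline B_r(q)\times[t_0-r^2,t_0]$, and write $\osc_rv$ for the oscillation of $v$ on $Q_r$. In the next lemma we also allow flows that are only defined for $t<0$, provided that away from the origin they converge smoothly up to $t=0$.

\begin{lemma}\label{lem:caloric}
Consider a blowup sequence converging to the static flow $P$, with center $(0,0)$.
\begin{itemize}
\item[(a)] Let $s\leq1/2$, and let $v$ be caloric in $\overline B_s\times[t_1-s,t_1]$, along a flow far out in the sequence. If $v\leq M'$ there, and $v\leq M\leq M'$ on $\partial B_s$, then $v\leq M+2e^{-1/s}(M'-M)$ at time $t_1$.
\item[(b)] Let $v_k$ be uniformly bounded on $Q_1$, with $(\partial_t-\Delta)v_k\to0$ uniformly. Then a subsequence converges away from the origin to a pair $v$ of smooth caloric functions on $P_1$ and $P_2$, and $\osc_sv_k\to\osc_sv$ for $s<1$.
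\end{itemize}
\end{lemma}
\begin{proof}
We have $(\partial_t-\Delta)|x|^2=-2n+2x\cdot\nu$ with $\nu\to0$. So $e^{-(t-t_1+s)/s^2}(2-|x|^2/s^2)$ is a supersolution, which gives (a). In (b) the convergence away from the origin follows from interior estimates. The limits are bounded, so they extend across the origin, as $n\geq2$. By (a), applied with small $s$, no oscillation is lost near the origin.
\end{proof}

\section{The structure of necks}\label{sec:necks}
We fix $x_0$ and $P\subset T_{x_0}X$, and a metric $\dd$ for the weak convergence of measures satisfying our area ratio bound. Given a center $(q,t_0)$, let $\alpha(r)$ be the supremum of
\[
r|A|+r^{-1}|(x-q)^\perp|
\]
over the part of the flow where $r\leq|x-q|\leq2r$ and $t_0-r^2\leq t\leq t_0$. The following estimate prevents the planes from drifting.

\begin{lemma}\label{lem:drift}
There are $K\in\mathbb N$ and $\epsilon_1>0$ with the following property. Suppose that $r,|q-x_0|\leq\epsilon_1$, that the flow is smooth with $|\theta|\leq\epsilon_1$ in $Q_{r/\epsilon_1}$, and that $\dd(r^{-1}(L_{t_0}-q),P)\leq\epsilon_1$. Then the flow is a small graph over $q+P$ in the region defining $\alpha(r)$, we have $\alpha(r)\leq1$, and
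\begin{equation}\label{eq:drift}
\alpha(r)\leq\frac1{20}\max_{|i|\leq K}2^{-|i|/2}\alpha(2^ir)+K\big(\osc_{2^Kr}\theta-\osc_{2^{-K}r}\theta+r\big).
\end{equation}
\end{lemma}
\begin{proof}
The first two claims follow from Lemma~\ref{lem:compact}. Suppose that \eqref{eq:drift} fails along a sequence with $K\to\infty$ and $2^K\epsilon_1\to0$. Rescale so that the center is $(0,0)$ and the scale is $1$, and write $\alpha=\alpha(1)>0$. The flows converge to $P$, and we have
\[
\alpha(2^i)\leq20\cdot2^{|i|/2}\alpha\ \text{ for }|i|\leq K,\qquad \osc_{2^K}\theta-\osc_{2^{-K}}\theta\leq\alpha/K,\qquad \nu=o(\alpha).
\]

We first claim that $H/\alpha\to0$ locally uniformly on $(P\setminus\{0\})\times(-\infty,0)$, along a subsequence. Let $M_+$ and $M_-$ be the maximum and minimum of $\theta$ on $Q_{2^K}$, and put $w_\pm=|M_\pm-\theta|/\alpha$. These are nonnegative and caloric on $Q_{2^K}$, and each is at most $1/K$ somewhere in $Q_{2^{-K}}$. Fix $s\leq1/2$. By Lemma~\ref{lem:caloric}(a), $w_+\leq2/K$ at some point of $\partial B_s\times[-2s,0]$. This point lies on the sheet over some $P_i$. By the Harnack inequality $w_+\to0$ locally uniformly on $(P_i\setminus\{0\})\times(-\infty,-2s)$. Letting $s\to0$ and passing to a diagonal subsequence, we find one sheet on which $w_+\to0$ for all $t<0$. In the same way $w_-\to0$ on one sheet.

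If these two sheets are the same, then the constant $w_++w_-$ tends to zero, and so $w_\pm\to0$ on both sheets. In either case, therefore, on each sheet one of $w_\pm$ tends to zero. Interior gradient estimates now give the claim.

Write the sheet over $P_i$ as the graph of $u$. Fix a unit vector $e\in P_i$, and let
\[
\tilde u(x,t)=\alpha^{-1}\big(u(x,t)-Du(e,0)x\big).
\]
The bounds for $\alpha(2^i)$ control $D^2u$ and $u-x\cdot Du$. They give
\begin{equation}\label{eq:ugrowth}
|\tilde u(x,0)|\leq C\max\{|x|^{1/2},|x|^{3/2}\}
\end{equation}
on larger and larger annuli. We also have $|\partial_t\tilde u|\leq C|H|/\alpha$. This is locally bounded where $-|x|^2/4\leq t\leq0$, by the bounds for $\alpha(2^i)$, and it tends to zero for $t<0$ by the claim. So $\tilde u$ is locally bounded on $(P_i\setminus\{0\})\times(-\infty,0]$.

The function $\tilde u$ satisfies $\partial_t\tilde u=g^{ab}(Du)D_{ab}\tilde u+o(1)$, where $Du\to0$ smoothly and the error tends to zero along with its derivatives. Hence a subsequence converges locally in $C^2$, up to $t=0$, to a caloric function that is independent of $t$. The limit is harmonic and satisfies \eqref{eq:ugrowth}, so it is linear. It follows that $D^2u$ and $u-x\cdot Du$ are $o(\alpha)$ on both sheets in the region defining $\alpha$, which is a contradiction.
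\end{proof}

\begin{definition}
A flow has an \emph{$\epsilon$-neck} of scale $r_0\leq\epsilon$ at time $t_0$, around $x_1\in B_\epsilon(x_0)$, if it is smooth for $t\in[t_0-r_0^2/\epsilon,t_0]$ and
\begin{enumerate}
\item $|\theta|\leq\epsilon$ in $B_{r_0/\epsilon}(x_1)$ at these times,
\item $\dd(r_0^{-1}(L_{t_0}-x_1),P)\leq\epsilon$,
\item $L_{t_0}\cap B_{r_0}(x_1)$ is connected.
\end{enumerate}
The neck is \emph{exact} if a local primitive of $\omega$ is exact on $L_{t_0}\cap B_{r_0}(x_1)$.
\end{definition}

Let $\chi$ be a standard cutoff function supported in $B_{r_0/8}(x_1)$, equal to $1$ on $B_{r_0/16}(x_1)$. We define the \emph{size} $\lambda$ of the neck by
\begin{equation}\label{eq:size}
\lambda^{-n}\int_N|A|^{2n}=\int_{L_{t_0}}\chi|A|^{2n},
\end{equation}
and we let $p$ be the center of mass of the measure $\chi|A|^{2n}dV$. Both depend smoothly on the Lagrangian. If $P$ has no allowed ordering, then the next proof shows that there are no $\epsilon$-necks for small $\epsilon$.

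\begin{prop}\label{prop:structure}
Consider a sequence of $\epsilon$-necks with $\epsilon\to0$. Then $\lambda+|p-x_1|=o(r_0)$. The flows rescaled by $r^{-1}$ about $(p,t_0)$ converge to the static flow $P$ whenever $\lambda\ll r\leq r_0$. For $r=\lambda$ they subconverge smoothly to a static surface congruent to $N$. If the necks are exact, then this surface is $N$, for an allowed ordering of the planes.
\end{prop}
\begin{proof}
Rescale so that $r_0=1$ and $(x_1,t_0)=(0,0)$. For $|q|\leq1$ let $s(q)\geq0$ be the least number such that $\dd(r^{-1}(L_0-q),P)\leq\epsilon_1$ for all $r\in(s(q),1]$. This function is lower semicontinuous, so it attains its minimum $s$ at some point $q$. Since $L_0\to P$, we have $s\to0$ and $q\to0$.

Use the center $(q,0)$, and let $\Sigma(l)=\sum_{j=0}^l\alpha(2^{-j})$. For each fixed $j\in\mathbb Z$ we have $\alpha(2^{-j})\to0$. We sum \eqref{eq:drift} over the scales $1,\ldots,2^{-l}$, where $2^{-l}>s$. The oscillation terms telescope, and $\sum_i2^{-|i|/2}<10$, so
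\[
\Sigma(l)\leq\tfrac12\Sigma(l+K)+o(1),
\]
uniformly in $l$. As $\alpha\leq1$ at scales above $s$, this shows first that $\Sigma(l)\leq2K+1$ whenever $2^{-l}>s$. Iterating, we then get
\begin{equation}\label{eq:dini}
\Sigma(l)\leq2^{-i}(2K+1)+o(1)\qquad\text{if }2^{-l-iK}>s.
\end{equation}
On each sheet the tangent planes vary by at most $C\Sigma(l)$ between the radii $2^{-l}$ and $1$. So \eqref{eq:dini} and Lemma~\ref{lem:compact} imply that the rescalings about $(q,0)$ at scales $s\ll r\leq1$ converge to $P$.

If $s=0$, then $L_0\cap B_1\setminus\{q\}$ consists of two sheets. Removing finitely many points cannot disconnect a manifold of dimension $n\geq2$, so this contradicts (3). Thus $s>0$. The rescalings at scale $s$ subconverge to a special Lagrangian current $S$, whose tangent cone at infinity is $P$. If $S=P+y$, then the rescalings about $q+sy$ converge to $P$ at all scales between $s/2$ and $1$, contradicting the choice of $q$. By Theorem~\ref{thm:class}, $S=y+\ell N'$ with $\ell>0$ and $N'$ congruent to $N$, and so the convergence is smooth. Exactness passes to the limit.

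We now have $|A|\leq C(|x-q|+s)^{-1}$ in $B_1$. By dominated convergence $\lambda/s\to\ell$ and $(p-q)/s\to y$, and the claims follow.
\end{proof}

Let us record some consequences for an $\epsilon$-neck with $\epsilon$ small. Put $\varrho=|x-p|+\lambda$. Around each point of $L_{t_0}\cap B_{2r_0}(x_1)$ the flow is a single smooth sheet in a backward parabolic ball of radius $c\varrho$, and
\begin{equation}\label{eq:curv}
|\nabla^lA|\leq C_l\varrho^{-1-l}.
\end{equation}
The neck is an embedded copy of $S^{n-1}\times\mathbb R$. For a large constant $R$, the estimate \eqref{eq:drift} and the bound for $\Sigma$ hold with center $(p,t_0)$ at the scales $R\lambda\leq r\leq r_0$. An exact neck determines an ordering of the planes, and this is locally constant in families. We always use this ordering.

\begin{prop}\label{prop:necks}
Let $(x_0,T)$ be a neck pinch, with planes $P$. Then $P$ is the only tangent flow. Given $\epsilon>0$ and any sufficiently small $r_0$, the flow $L^h$ has an exact $\epsilon$-neck of scale $r_0$ around $x_0$ at time $t$, for all $(h,t)$ near $(0,T)$ with $t<T(h)$. As $(h,t)\to(0,T)$ we have $(p,\lambda)\to(x_0,0)$, and changing $r_0$ changes $p$ and $\lambda$ by $o(\lambda)$.
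\end{prop}
\begin{proof}
We first take $r_0=r_j$ for large $j$. Apply \eqref{eq:pointwise} to $\theta^2$, from a fixed time at which $\int\theta^2\rho_{x_0,T}$ is small. This shows that $\theta\to0$ uniformly as $(h,x,t)\to(0,x_0,T)$, which gives (1). Let $h$ lie in a small convex neighborhood of $0$, depending on $j$. By Lemma~\ref{lem:compact}, the slices $r_j^{-1}(L^h_t-x_0)$ with $|t-T|\leq r_j^2$ and $t<T(h)$ are close to $P$, smoothly away from the origin. This gives (2). It also shows that the topology of $L^h_t\cap B_{r_j}(x_0)$ is independent of $(h,t)$.

This set has no closed component, since $\mathrm{Re}\,\Omega$ is exact in the ball and positive on $L_t^h$. If it were disconnected for infinitely many $j$, then it would have two components, each converging to one of the planes. White's theorem, applied to each component, would show that $(x_0,T)$ is not singular. So (3) holds.

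Proposition~\ref{prop:structure}, with $j\to\infty$, shows that the curvature near $x_0$ tends to infinity as $(h,t)\to(0,T)$. For fixed $r_0$, \eqref{eq:curv} then forces $(p,\lambda)\to(x_0,0)$. Changing $r_0$ changes the integrals that define $\lambda$ and $p$ by bounded amounts, which gives the last claim. For $n\geq3$ the neck is simply connected, and so exact. For $n=2$ the period of a primitive of $\omega$ around the neck is independent of $(h,t)$, and it is $O(\lambda^2)$, so it vanishes.

Finally, fix $r\leq r_j$ and let $t\to T$. By Proposition~\ref{prop:structure} the flow rescaled by $r^{-1}$ about $(x_0,T)$ is close to $P$, with an error that tends to zero as $j\to\infty$, uniformly in $r$. So the tangent flow is unique, and the argument above applies to all small $r_0$.
\end{proof}

This proves the first sentence of Theorem~\ref{thm:rate}. The rescalings at $(x_0,T)$ converge to $P$ smoothly away from the origin, up to the final time. Since $P$ has density two at the origin, the single sheet property shows that
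\begin{equation}\label{eq:small}
\lambda(t)+|p(t)-x_0|=o(\sqrt{T-t}).
\end{equation}
Letting $t\to T$ in the bound for $\Sigma$, we also obtain
\begin{equation}\label{eq:diniT}
\sum_{j\geq0}\alpha(2^{-j}r_0)<\infty\qquad\text{for the center }(x_0,T).
\end{equation}

\section{Nondegenerate neck pinches}\label{sec:nondeg}
\subsection{The heat equation near a neck}
Consider a center $(q,t_0)$ about which the flow has two sheets at radius $r$. Let $[v]_r$ be the average of $v(\cdot,t_0)$ over $\partial B_r(q)$ on the $P_2$-sheet, minus the same average on the $P_1$-sheet. Fix $\delta\in(0,1/4]$, and choose $\eta>0$ with $4C_0\eta^\delta\leq1$, where $C_0\geq1$ is the dimensional constant in the next proof. We say that $v$ is \emph{positively split} at scale $r$ if
\[
[v]_{\eta r}>\tfrac12\osc_rv.
\]
It is \emph{negatively split} if $-v$ is positively split.

\begin{lemma}\label{lem:split}
Suppose that the flow rescaled by $r^{-1}$ about the center is sufficiently close to $P$, in the sense of Lemma~\ref{lem:caloric}. Let $v$ be caloric in $Q_r$.
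\begin{itemize}
\item[(a)] If $v$ is positively split at scale $r$, then it is positively split at scale $\eta r$. Moreover $\osc_{\eta r}v\geq\eta^\delta\osc_rv$, and $[v]_s>0$ for $s\in[\eta^2r,\eta r]$.
\item[(b)] If $v$ is not split at scale $\eta r$, then $\osc_{\eta r}v\leq\eta^{1-\delta}\osc_rv$.
\end{itemize}
\end{lemma}
\begin{proof}
Normalize $\osc_rv=1$. By Lemma~\ref{lem:caloric}(b) and the interior estimates for the heat equation on $\mathbb R^n$, there is a number $a$ such that
\[
\big|[v]_s-a\big|+\big|\osc_sv-|a|\big|\leq C_0\eta\qquad\text{for }s\in[\eta^2r,\eta r].
\]
If $|a|>3C_0\eta$, then $v$ is split at scale $\eta r$, with the sign of $a$. Otherwise $\osc_{\eta r}v\leq4C_0\eta\leq\eta^{1-\delta}$. This proves (b). In (a) we have $[v]_{\eta r}>1/2$, so $a>3C_0\eta$ and $\osc_{\eta r}v>1/2$.
\end{proof}

The lemma applies in three situations: to an $\epsilon$-neck with center $(p,t_0)$, for $R\lambda\leq r\leq r_0$; to a neck pinch with center $(x_0,T)$, for small $r$; and to the static flow $N$, for $r\geq R$. Here $R$ and $\epsilon$ depend on $\delta$.

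For a function $v$ on an $\epsilon$-neck, let $F(v)$ be minus the first variation of $\lambda^2$ in the direction $J\nabla v$. Thus
\[
\partial_t\lambda^2=-F(\theta),\qquad \partial_s\lambda^2=-F(v^s)\ \text{ along }L^{sh}_t.
\]
If $v$ is caloric, then interior estimates give $|\nabla^lv|\leq C_l\varrho^{-l}\osc_{2\varrho}v$ for $l\geq1$. Differentiating \eqref{eq:size} and using \eqref{eq:curv}, we get
\begin{equation}\label{eq:Fbound}
|F(v)|\leq C\sum_{j\geq1,\ 2^j\lambda\leq r_0}2^{-(n+2)j}\osc_{2^j\lambda}v,
\end{equation}
where the $j$th term bounds the contribution of the region $\varrho\sim2^j\lambda$. On $N$ itself, \eqref{eq:phi} gives $F(\phi)=1$.

\begin{prop}\label{prop:F}
Consider an exact $\epsilon$-neck, with $\epsilon$ small depending on $\delta$. If $v$ is caloric in $Q_{r_0}$ and positively split at scale $r_0$, then $F(v)>0$ and
\begin{equation}\label{eq:F}
\osc_rv\leq CF(v)(r/\lambda)^\delta\qquad\text{for }\lambda\leq r\leq r_0.
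\end{equation}
Along any such sequence for which the flows at scale $\lambda$ converge to $N$, we have $(v-c)/F(v)\to\phi$ smoothly, for suitable constants $c$.
\end{prop}
\begin{proof}
We first show that an ancient caloric function $w$ on $N$ with $\osc_rw\leq Cr^\delta$ for $r\geq1$ is of the form $c+c'\phi$. Subtract a multiple of $\phi$ so that $[w]_{\eta R}=0$. Then $w$ is not split at scale $R$, and so by Lemma~\ref{lem:split}(a) it is not split at any scale $\eta^{-j}R$. By Lemma~\ref{lem:split}(b), $w$ is either constant or grows at least like $r^{1-\delta}$. So it is constant.

By Lemma~\ref{lem:split}(a), $v$ is positively split at all scales $\eta^jr_0$, down to one $r_1\in[R\lambda,R\lambda/\eta)$. Normalize $\osc_{r_1}v=1$. Then $\osc_rv\leq C(r/\lambda)^\delta$ for $\lambda\leq r\leq r_0$, and $[v]_{\eta r_1}>1/2$. Along a sequence of flows converging to $N$, the functions $v-c$ therefore subconverge to $c'\phi$ with $c'>0$. By \eqref{eq:Fbound} the regions $\varrho\gg\lambda$ contribute uniformly little to $F(v)$, so $F(v)\to c'$. This proves the last claim. By Proposition~\ref{prop:structure} it also shows that $F(v)$ has a uniform positive lower bound once $\epsilon$ is small, which gives \eqref{eq:F}.
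\end{proof}

\begin{prop}\label{prop:dichotomy}
Let $(x_0,T)$ be a neck pinch, and let $v$ be caloric on $L_t$ for $t\in[t_1,T)$. With center $(x_0,T)$, exactly one of the following holds for small $r$.
\begin{itemize}
\item[(a)] $\osc_rv\leq C_\delta r^{1-\delta}$ for every $\delta>0$.
\item[(b)] $\osc_rv\geq c_\delta r^\delta$ for every $\delta>0$, and $[v]_r$ has a fixed sign. We call $v$ \emph{positive} or \emph{negative} according to this sign.
\end{itemize}
Suppose that $v$ is positive, and that $v^h$ is caloric along $L^h$, with $v^h\to v$ smoothly at time $t_1$ as $h\to0$. Then for each $\delta$ there are arbitrarily small $r_0$ such that, for $(h,t)$ near $(0,T)$ with $t<T(h)$, the function $v^h$ is positively split at scale $r_0$ about $(p,t)$, and
\begin{equation}\label{eq:key}
F(v^h)\geq c\lambda^\delta
\end{equation}
for a constant $c>0$.
\end{prop}
\begin{proof}
Fix $\delta$. If $v$ is split at no small scale, then Lemma~\ref{lem:split}(b) gives the bound in (a). If it is split at a small scale $r$, then by Lemma~\ref{lem:split}(a) it is split at all scales $\eta^jr$, and we get (b). The two bounds are incompatible, so the alternative does not depend on $\delta$.

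Let $v$ be positively split at a small scale $r_0$. By \eqref{eq:curv}, the flows $L^h$ and the functions $v^h$ satisfy uniform estimates away from $x_0$. In $B_s(x_0)$, for $t\geq T-s$, the maximum principle bounds $v^h$ by its values on the parabolic boundary, and there $v^h$ is close to $v$. Taking $s$ small, we see that as $(h,t)\to(0,T)$ the quantities $\osc_{r_0}v^h$ and $[v^h]_{\eta r_0}$ with center $(p,t)$ converge to those of $v$ with center $(x_0,T)$. So $v^h$ is positively split, and \eqref{eq:key} is \eqref{eq:F} with $r=r_0$.
\end{proof}

We will need to know that nearby flows can only develop neck pinches in the neck region. The equality of the two angles is shown by an argument that goes back to Neves~\cite{Neves07}.

\begin{lemma}\label{lem:pinch}
Let $\epsilon$ be small, and suppose that a flow has an exact $\epsilon$-neck of scale $r_0$ around $x_1$ at all times $t\in[t_1,T')$. Either $\lambda(t)$ is bounded below and there is no singularity in $B_{r_0}(x_1)$ at time $T'$, or $\lambda(t)\to0$ and this ball contains exactly one singular point, which is a neck pinch. In the second case, a caloric function that is positively split at scale $r_0$ at all these times is positive at the neck pinch.
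\end{lemma}
\begin{proof}
By \eqref{eq:Fbound}, $\lambda^2$ is Lipschitz in $t$. If its limit is positive, then we use \eqref{eq:curv}. Otherwise let $x'$ be a limit point of $p(t)$. Then $x'$ is singular, and by the estimates in backward parabolic balls it is the only singular point in $B_{r_0}(x_1)$. In particular $p(t)\to x'$.

By Proposition~\ref{prop:structure}, at all small scales about $(x',T')$ the flow is a small graph over $P$ on an annulus. Any tangent flow is therefore a union of two minimal cones with densities close to $1$. By Allard's theorem these are planes. They are transverse and Lagrangian, with angles $\theta_1,\theta_2$.

To see that $\theta_1=\theta_2$, rescale along a sequence converging to this tangent flow, and consider the times $t\in[-2,-1]$. As in \eqref{eq:small}, the rescaled $\lambda$ and $p$ tend to zero at both ends of this interval. Let $\vartheta$ be a primitive of $\omega$ with $|\vartheta|\leq C|x|$. Take a point on each sheet at distance $s$ from the origin, moving with the flow, and let $\beta(t)$ be the integral of $\vartheta$ along a path in the neck joining them. By exactness the choice of path is irrelevant. At $t=-2,-1$ we can use a path of length $O(s)$, so $\beta=O(s^2)$ at these times. On the other hand $\frac{d\beta}{dt}$ is the difference of the values of $\vartheta(H)-\theta$ at the two endpoints, which tends to $\theta_1-\theta_2$. Letting $s\to0$ gives $\theta_1=\theta_2$.

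For the last claim, Lemma~\ref{lem:split}(a) gives $\osc_rv\geq cr^\delta$ and $[v]_r>0$ for $R\lambda\leq r\leq\eta r_0$, with center $(p(t),t)$. Now let $t\to T'$.
\end{proof}

\subsection{Nondegeneracy}
Let $(x_0,T)$ be a neck pinch, and let $M_\tau=e^{\tau/2}(L_{T-e^{-\tau}}-x_0)$ be the rescaled flow. Write $\underline\theta_\tau$ and $\|\cdot\|_\tau$ for the average of $\theta$ and the $L^2$-norm on $M_\tau$, with respect to the weight $e^{-|x|^2/4}$.

\begin{definition}
The neck pinch is \emph{nondegenerate} if, as $\tau\to\infty$, the functions $(\theta-\underline\theta_\tau)/\|\theta-\underline\theta_\tau\|_\tau$ on $M_{\tau+s}$, for $s\in(0,2]$, converge to $-c_n$ on $P_1$ and to $c_n$ on $P_2$. Here $c_n^{-2}=2(4\pi)^{n/2}$, and the planes are ordered so that the neck is $P_1\#P_2$.
\end{definition}

For $n=2$ this is Sz\'ekelyhidi's notion \cite[Definition 19]{Sz26}.

\begin{prop}\label{prop:nondeg}
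A neck pinch is nondegenerate if and only if $\theta$ is positive. At a degenerate neck pinch, $\lambda(t)\leq C_\delta(T-t)^{1-\delta}$ for every $\delta>0$.
\end{prop}
\begin{proof}
If $\theta$ were negative, then \eqref{eq:key} would make $\lambda(t)$ increase near $T$, which is impossible.

Suppose that $\theta$ is positive, and let $b=\osc_r\theta$ with center $(x_0,T)$, where $r=e^{-\tau/2}$. Since $\theta\to0$ at the singular point, Lemma~\ref{lem:split}(a) gives $|\theta|\leq Cb\,s^\delta$ on $Q_{sr}$, for all $s\geq1$. By Lemma~\ref{lem:caloric}(b), the rescalings of $\theta/b$ subconverge to ancient caloric functions on the two planes. These have sublinear growth, so they are constants, and the constant on $P_2$ exceeds that on $P_1$ by $1$. By dominated convergence the neck pinch is nondegenerate. We also find that
\begin{equation}\label{eq:slow}
\osc_{sr}\theta/\osc_r\theta\to1\quad\text{as }r\to0,\text{ for every }s>0.
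\end{equation}

Suppose now that $\theta$ satisfies Proposition~\ref{prop:dichotomy}(a). Then $\|\theta-\underline\theta_\tau\|_\tau\leq Ce^{-\tau/4}$. At a nondegenerate neck pinch Fatou's lemma gives
\[
\liminf_{\tau\to\infty}\|\theta-\underline\theta_{\tau+1}\|_{\tau+1}/\|\theta-\underline\theta_\tau\|_\tau\geq1,
\]
so our neck pinch is degenerate.

To bound $\lambda$ we improve the decay of $\theta$. Let $E(r)$ be the minimum of $\osc_r(\theta-\ell)$ over linear functions $\ell$ on $T_{x_0}X$, extended to $\mathbb R^m$ by projection, and let $\ell_r$ attain it. Since $P$ spans $T_{x_0}X$, we have $|\ell_r|\leq Cr^{-1}\osc_r\theta\leq Cr^{-\delta}$. We claim that $E(r)\leq Cr^{2-\delta}$. If not, then the finite numbers
\[
\Gamma_k=\sup_{r\leq r_0}\frac{E(r)}{r^{2-\delta}+k^{-1}r^{1/2}}
\]
tend to infinity. Choose $r_k$ at which the quotient is at least $\Gamma_k/2$. Then $r_k\to0$, and
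\begin{equation}\label{eq:E}
E(sr_k)\leq2\max\{s^{2-\delta},s^{1/2}\}E(r_k)\qquad\text{for }sr_k\leq r_0.
\end{equation}
Let $v_k$ be $(\theta-\ell_{r_k})/E(r_k)$, on the flow rescaled by $r_k^{-1}$. Then $|(\partial_t-\Delta)v_k|\leq Cr_k^{2-\delta}/E(r_k)\to0$. Comparing the functions $\ell_r$ at consecutive dyadic scales, \eqref{eq:E} gives $\osc_sv_k\leq Cs^{2-\delta}$ for $s\geq1$. So, up to constants, the $v_k$ subconverge to an affine function on each plane. Using \eqref{eq:E} with $s\to0$, we see that these two functions agree at the origin. As $P_1\oplus P_2=T_{x_0}X$, they are the restrictions of a single affine function $\ell$. But then $\osc_1(v_k-\ell)\to0$, contradicting the definition of $E(r_k)$. This proves the claim.

Let $r=\sqrt{T-t}$. By \eqref{eq:small} and the claim, with center $(p(t),t)$ we have
\[
\osc_s\theta\leq E(s+2r)+2s|\ell_{s+2r}|\leq Cr^{-\delta}(r^2+s).
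\]
So \eqref{eq:Fbound} gives $|\partial_t\lambda^2|\leq Cr^{-\delta}(r^2+\lambda)$. The function $y=\lambda^2+(T-t)^2$ therefore satisfies $|\partial_t\sqrt y|\leq C(T-t)^{-\delta/2}$, and it tends to zero as $t\to T$. Integrating gives the bound for $\lambda$.
\end{proof}

\section{Perturbing the initial condition}\label{sec:perturb}
Suppose that all singular points at time $T$ are neck pinches. They are isolated by \eqref{eq:curv}, so there are finitely many, say $x_0,\ldots,x_l$. We first produce a variation with prescribed signs at these points.

\begin{lemma}\label{lem:control}
There is a caloric function $v$ on $L_t$, for $t\in[0,T)$, that is positive at $x_0$ and negative at $x_1,\ldots,x_l$.
\end{lemma}
\begin{proof}
For small $r$ choose a smooth function $v'$ on $L_{T-4r^2}$ with $|v'|\leq1$, as follows. After rescaling by $r^{-1}$, on larger and larger annuli as $r\to0$, it equals $(-1,1)$ on the two sheets at $x_0$, and $(1,-1)$ on the two sheets at the other points. Extend $v'$ to later times as a caloric function. As $r\to0$ its rescalings converge to bounded caloric functions on planes with constant initial values, and so to these constants. Hence for small $r$ the function $v'$ is split at scale $r$ at each $(x_i,T)$, with the required signs. The same is true of any caloric function that is uniformly close to $v'$ for $t\geq T-2r^2$. By \eqref{eq:pointwise}, it suffices for this that it be close to $v'$ in $L^2$ at time $T-4r^2$.

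The values at time $T-4r^2$ of the smooth caloric functions defined from time $0$ are dense in $L^2$. Indeed, if $w$ is orthogonal to all of them, then the solution of the conjugate heat equation with terminal value $w$ vanishes at time $0$. By backward uniqueness~\cite{LM} for parabolic equations with smooth coefficients on a closed manifold, $w=0$. We can therefore find $v$ that is split at scale $r$ with the required signs, and we conclude by Lemma~\ref{lem:split}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Around each $x_i$ we have a neck of some small scale, given by Proposition~\ref{prop:necks}, with size $\lambda_i(h,t)$. Outside of these necks the curvature of $L_t$ is bounded up to time $T$, and on their boundaries the curvature of $L^h_t$ is bounded by \eqref{eq:curv}. By the maximum principle for $|A|^2$, the curvature of $L^h_t$ is bounded outside of the necks for all $(h,t)$ near $(0,T)$. So for small $h$, a singularity at a time close to $T$ can only occur as in Lemma~\ref{lem:pinch}.

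We first prove (b). By Proposition~\ref{prop:nondeg} the angle $\theta$ is positive. Applying \eqref{eq:key} to the angles of the flows $L^h$ gives $\partial_t\lambda_0^{2-\delta}\leq-c$ for $(h,t)$ near $(0,T)$. Fix $t_1<T$ very close to $T$, so that $\lambda_0(0,t_1)$ is very small. For small $h$ it follows that
\[
t_1<T(h)\leq t_1+c^{-1}\lambda_0(h,t_1)^{2-\delta}.
\]
So $T(h)\to T$ as $h\to0$. By Lemma~\ref{lem:pinch} there is a single singular point at time $T(h)$, and it is a neck pinch at which $\theta$ is positive. By Proposition~\ref{prop:nondeg} it is nondegenerate.

For (a), let $h=v(\cdot,0)$, with $v$ from Lemma~\ref{lem:control}. Write $T(s)$ and $\lambda_i(s,t)$ for $T(sh)$ and $\lambda_i(sh,t)$. We apply \eqref{eq:key} to $\pm v^s$. For $s\in[0,s_0]$, and $t<T(s)$ in a fixed interval around $T$, this gives
\begin{equation}\label{eq:monotone}
\partial_s\lambda_0^{2-\delta}\leq-c,\qquad \partial_s\lambda_i^{2-\delta}\geq c\quad\text{for }i\geq1.
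\end{equation}
By decreasing $s_0$ we can assume that every $T(s)$ exceeds the left endpoint of this interval.

Let $\hat T(s)=\min\{T(s),T\}$, which is lower semicontinuous. We claim that its minimum on any interval $[s',s'']\subset[0,s_0]$ is attained at an endpoint. If not, then it is attained at an interior point $s$, with $T(s)<\hat T(s'),\hat T(s'')$. For $t<T(s)$ all flows with parameters in $[s',s'']$ exist, so \eqref{eq:monotone} gives
\[
\lambda_i(s,t)\geq\min\{\lambda_i(s',t),\lambda_i(s'',t)\}
\]
for every $i$. The right hand side is bounded below as $t\to T(s)$. Then $L^{sh}$ has no singularity at time $T(s)$, which is a contradiction.

If $\hat T(s)=T$ for some $s>0$, then by the claim all flows with parameters in $[0,s]$ exist until time $T$. Then \eqref{eq:monotone} gives $\lambda_0(0,t)^{2-\delta}\geq cs$ for all $t<T$ near $T$, which is false. So $T(s)<T$ for $s>0$. By the claim, applied to $[0,s]$, the function $T(s)$ is nonincreasing. Being lower semicontinuous, it is continuous from the right. For $i\geq1$ we have $\lambda_i(s,t)\geq\lambda_i(0,t)$, which is bounded below for $t<T(s)$. By Lemma~\ref{lem:pinch}, the flow $L^{sh}$ therefore has a single singular point. It is a neck pinch at which $v^s$ is positive, and by Proposition~\ref{prop:necks} it tends to $(x_0,T)$ as $s\to0$.

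Let $Z\subset(0,s_0)$ be the set of parameters for which this neck pinch is degenerate. It is relatively closed by (b). Let $s'\in Z$, and let $\delta>0$ be arbitrarily small. We apply Propositions~\ref{prop:dichotomy} and \ref{prop:nondeg} with $L^{s'h}$ as the original flow, and write $\lambda$ for the corresponding neck size. For $s>s'$ close to $s'$, and $t<T(s)$ close to $T(s)$, integrating \eqref{eq:key} over $[s',s]$ gives
\[
c(s-s')\leq\lambda(s',t)^{2-\delta}\leq C(T(s')-t)^{(1-\delta)(2-\delta)}.
\]
Let $t\to T(s)$. As $\delta$ is arbitrary, for every $\beta>1/2$ we get
\[
\lim_{s\downarrow s'}\frac{T(s')-T(s)}{(s-s')^\beta}=\infty.
\]
So the finite measure $-dT$ has infinite $\beta$-dimensional density at every point of $Z$. By the Vitali covering lemma $\mathcal H^\beta(Z)=0$, and hence $\dim Z\leq1/2$.
\end{proof}

\begin{remark}
For $n=2$ it matters in (b) that the perturbation is Hamiltonian. The period around the neck is conserved by the flow and is $O(\lambda^2)$, so a perturbation that makes it nonzero prevents the neck from pinching.
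\end{remark}

\section{Existence of singularities}\label{sec:exist}
As in \cite{Neves13,Sz26}, we force a neck to pinch by opening the angle between its ends. Let $f$ be a smooth function supported in a small ball around $x_0$, with $df(x_0)=0$, whose Hessian at $x_0$ has trace $0$ on $P_1$ and trace $1$ on $P_2$. Let $S_\kappa$ be the flow of $J\nabla f$.

\begin{prop}\label{prop:exist}
Let $L^j$ be graded Lagrangians with uniformly bounded angles and area ratios, that are exact in a fixed ball around $x_0$. Suppose that there are $p_j\to x_0$ and $\lambda_j\to0$ such that
\begin{enumerate}
\item $|\nabla^lA|\leq C_l(|x-p_j|+\lambda_j)^{-1-l}$ on $L^j$,
\item $\lambda_j^{-1}(L^j-p_j)\to N$, and $s_j^{-1}(L^j-p_j)\to P$ whenever $\lambda_j\ll s_j\to0$,
\item $\theta\to0$ uniformly as $j\to\infty$ and $x\to x_0$.
\end{enumerate}
Then along a subsequence there are $\kappa_j\to0$ such that the flow starting from $S_{\kappa_j}(L^j)$ first becomes singular at a time $T_j\to0$, at a single nondegenerate neck pinch.
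\end{prop}
\begin{proof}
Passing to a subsequence, we can choose $0<\rho_j\leq\kappa_j\to0$ such that $|\theta|\leq\kappa_j^2$ on $L^j\cap B_{2\sqrt{\rho_j}}(x_0)$, and $\lambda_j+|p_j-x_0|\leq\kappa_j^{10}\rho_j$. Replace $L^j$ and $p_j$ by their images under $S_{\kappa_j}$. Then (1) and (2) still hold, and in $B_{\sqrt{\rho_j}}(x_0)$ we have
\[
\theta=\kappa_j\big(\mathrm{tr}_{TL^j}\nabla^2f+o(1)\big).
\]
Consider the flows for $t<T_j'=\min\{T_j,\rho_j^2\}$. By \eqref{eq:pointwise}, $|\theta|\leq C\kappa_j$ in $B_{\sqrt{\rho_j}/2}(x_0)$. Using pseudolocality in a fixed small ball around $x_0$, and the maximum principle outside of it, we have $|A|\leq C/|x-p_j|$ wherever $|x-p_j|\geq C(\sqrt t+\lambda_j)$.

At scale $\lambda_j$ the flows exist for a definite time by (1), and by Lemma~\ref{lem:compact} they converge smoothly to the static flow $N$. It follows that $T_j/\lambda_j^2\to\infty$. At any scales $s_j\gg\lambda_j$ with $s_j^2<T_j'$, the flows converge to $P$ for $t\in[0,1]$. At these scales $\theta/\kappa_j$ converges to bounded caloric functions on $P_1$ and $P_2$ with initial values $0$ and $1$, and so to these constants.

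Fix a small $\epsilon$. It follows that there is $R'$ such that for large $j$, all $t\in[R'\lambda_j^2,T_j')$ and all $r_0\in[\epsilon\sqrt t/2,\epsilon\sqrt t]$, the flow has an $\epsilon$-neck of scale $r_0$ around $p_j$ at time $t$. Moreover $\theta$ is positively split at scale $r_0$, with $\osc_{r_0}\theta\geq\kappa_j/2$. Here the connectedness, the exactness and the ordering of the planes hold at $t=R'\lambda_j^2$ by the convergence to $N$, and they persist by continuity.

If $T_j\leq\rho_j^2$, then we are done, by Lemma~\ref{lem:pinch} with $r_0=\epsilon\sqrt{T_j}/2$ and Proposition~\ref{prop:nondeg}. Suppose that $T_j>\rho_j^2$. On each interval $[t/4,t]$ use the scale $r_0=\epsilon\sqrt t/2$. By \eqref{eq:F},
\begin{equation}\label{eq:shrink}
\partial_t\lambda^{2-\delta}\leq-c\kappa_jr_0^{-\delta}.
\end{equation}
So $\lambda$ decreases on each such interval. By Proposition~\ref{prop:structure}, doubling $r_0$ changes $\lambda$ by a factor of less than $\sqrt2$. Iterating from times of order $\lambda_j^2$, we get $\lambda(t)/\sqrt t\leq C(\lambda_j/\sqrt t)^{1/2}$. At $t=\rho_j^2/4$ this gives $\lambda\leq C\kappa_j^5r_0$. For large $j$, \eqref{eq:shrink} then makes $\lambda$ vanish before time $\rho_j^2$, which is a contradiction.
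\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:late}]
For (a) we can assume that $r$ is small, so that $L_t\cap B_r(x_0)$ is embedded for $t$ near $T$, and is smooth up to time $T$ away from $x_0$. Let $T'$ be close to $T$. For $t\in[T',T)$, in the annulus $B_{3r/4}\setminus B_{r/4}$, $L_t$ is the graph of $du_t$ over $L_{T'}$. Here $u_t$ is obtained by integrating $\theta$ in time, and is small in $C^\infty$. Cutting off $u_t$ gives a Hamiltonian isotopy $\hat L_t$, with $\hat L_{T'}=L_{T'}$, such that $\hat L_t=L_t$ in $B_{r/4}$ and $\hat L_t=L_{T'}$ outside of $B_{3r/4}$. By Propositions~\ref{prop:structure} and \ref{prop:necks}, for $t_j\to T$ the Lagrangians $\hat L_{t_j}$ satisfy the hypotheses of Proposition~\ref{prop:exist}. We take $S_{\kappa_j}(\hat L_{t_j})$ for large $j$.

For (b), choose angles $\varphi_j$ with rational tangents and sum $\pi$. Then $P_1$ and $P_2$ project to special Lagrangian tori with the same angle, as in \cite{STW}. On a fixed small annulus around the origin, $\lambda_jN$ is the graph over $P$ of an exact form that tends to zero smoothly as $\lambda_j\to0$. Cutting off its potential, we glue $\lambda_jN$ into the union of the two tori. The resulting $L^j$ have $\theta\to0$ uniformly, and Proposition~\ref{prop:exist} applies.
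\end{proof}

\section{The rate of pinching}\label{sec:rate}
It remains to prove the asymptotics in Theorem~\ref{thm:rate}. Let $(x_0,T)=(0,0)$ be a nondegenerate neck pinch. We put
\[
r=\sqrt{-t}=e^{-\tau/2},\qquad \mu=\lambda/r,\qquad F=F(\theta)=-\partial_t\lambda^2,\qquad b=\osc_r\theta,
\]
where $b$ uses the center $(0,0)$. Primes denote $\frac{d}{d\tau}=r^2\frac{d}{dt}$. By \eqref{eq:small} we have $\mu\to0$. From the proof of Proposition~\ref{prop:nondeg} we know that $b$ is nonincreasing in $\tau$, that $b\geq cr^\delta$, that $b(\tau+s)/b(\tau)\to1$, and that $|\theta|\leq Cb(1+|x|/r)^\delta$ on $L_t$. We fix $\delta=1/100$, and a corresponding $r_0$ from Proposition~\ref{prop:dichotomy}. We start with some rough bounds.

\begin{lemma}\label{lem:rough}
We have $\log b/\log\mu^2\to1$, $0<F\leq Cb\leq C\mu^{2-\delta}$, and $|p|/r+r|\partial_tp|\leq C\mu^{3/4}$. With center $(p(t),t)$, for $\lambda\leq s\leq r_0$ we have
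\[
\alpha(s)\leq CW(s),\qquad\text{where }W(s)=(\lambda/s)^{1/2}+b(1+s/r)^{1/2}.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:Fbound} and \eqref{eq:F} we have $cb\mu^\delta\leq F\leq Cb$. Integrating the upper bound over $[t,0)$ gives $\mu^2\leq Cb$. The lower bound says that $-\partial_t\lambda^{2-\delta}\geq cbr^{-\delta}$, and integrating over $[t,t/2]$ gives $b\leq C\mu^{2-\delta}$. The same argument works for every $\delta>0$, after a change of $r_0$ that does not affect the asymptotics of $\lambda$. So $\log b/\log\mu^2\to1$.

Differentiating the definition of $p$, as in \eqref{eq:Fbound}, gives $|\partial_tp|\leq CF/\lambda$. Hence $r|\partial_tp|\leq C\mu^{1-\delta}\leq Cb^{(1-\delta)/2}$. Integrating, $|p|/r\leq Cb^{(1-\delta)/2}\leq C\mu^{3/4}$.

For the last claim note that $2^{-|i|/2}W(2^is)\leq W(s)$, and $\osc_{2^Ks}\theta+s\leq CW(s)$. Also $W\geq c$ at scales comparable to $\lambda$ or to $r_0$. Applying \eqref{eq:drift} where $\alpha/W$ is nearly maximal gives the bound.
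\end{proof}

We now test the heat equation for $\theta$ against approximations of $\phi$. Let $\rho=\rho_{0,0}$ and $z=|x-p|/r$. Let $\zeta=\chi\,\zeta_0(z/\mu)$, where $\zeta_0$ vanishes on $[0,R]$ and equals $1$ on $[2R,\infty)$. On the support of $\zeta$ let $\sigma=-1$ on the $P_1$-sheet and $\sigma=1$ on the $P_2$-sheet. Define
\[
B=\int_{L_t}\sigma\zeta\theta\,z^{2-n}\rho,\qquad I_0=\int_{L_t}\sigma\zeta\theta\,G(z)\rho,\qquad I=\int_{L_t}\sigma\zeta\theta\,\big(G(z/\mu)+\Phi\big)\rho.
\]
Let $\Phi_\mu=\Phi$ if $n\geq3$, and $\Phi_\mu=\Phi-\frac12\log\mu$ if $n=2$. Let $e_n=(4\pi)^{-n/2}|S^{n-1}|=2^{1-n}/\Gamma(n/2)$. Recall that $\theta/b$ subconverges to pairs of constants that differ by $1$. So
\begin{equation}\label{eq:BI}
B=(2e_n+o(1))b,\qquad I_0=(c_0+o(1))b,\qquad I=(1+o(1))\Phi_\mu b,
\end{equation}
where $c_0$ is the Gaussian average of $G(|x|)$ on $\mathbb R^n$. For $n=2$ we have $2e_2=1$ and $c_0=\frac14(\log4-\gamma)$.

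\begin{lemma}\label{lem:ode}
There is an integrable function $D(\tau)$ such that
\begin{align}
I_0'&=(e_n+o(1))\Phi_\mu F-(\tfrac12e_n+o(1))b,\label{eq:I0}\\
I'&=\mu^{n-2}\Big[\Big(\frac{F}{4\mu^2}-\frac12\Big)B+o(F)+O(b\mu^{1/10})\Big]+DI.\label{eq:I}
\end{align}
\end{lemma}
\begin{proof}
Let $c=c(t)=O(b)$ be the constant from Proposition~\ref{prop:F}, so that $(\theta-c)/F\to\phi$ and $|\theta-c|\leq CF(\varrho/\lambda)^\delta$. For a test function $\psi$, \eqref{eq:mon} and integration by parts give
\begin{equation}\label{eq:test}
\frac{d}{dt}\int\theta\psi\rho=\int(\theta-c)\Delta\psi\,\rho+\int\big[\theta\,\partial_t\psi\,\rho+(2\theta-c)\nabla\psi\cdot\nabla\rho\big]-\int\theta\psi\mathcal D\rho.
\end{equation}
We multiply this by $r^2$ and estimate the three terms in turn. Terms with derivatives of $\chi$ are exponentially small in $r^{-2}$, and we omit them.

\emph{The first term.} Take $\psi=\sigma\zeta(G(z/\mu)+k)$, with $k$ constant in space. By Green's formula and \eqref{eq:phiexp},
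\[
\int_{N\cap B_S}\phi\,\Delta\big(\sigma\zeta_0(G+k)\big)=|S^{n-1}|(\Phi-k)+o(1+|k|)\qquad\text{as }S\to\infty.
\]
Where $\zeta=1$ we have $|\Delta\psi|\leq C\lambda^{n-2}\varrho^{-n}W(\varrho)$, by Lemma~\ref{lem:rough}, because $G(|x|)$ is harmonic on $\mathbb R^n\setminus\{0\}$. Summing over dyadic annuli, the region $\varrho\geq S\lambda$ contributes at most $CF\mu^{n-2}(S^{\delta-1/2}+b\mu^{-\delta})$. Hence the first term is
\[
F\mu^{n-2}\big(e_n(\Phi-k)+o(1+|k|)\big).
\]
For $I$ we have $k=\Phi$, and we get $o(F\mu^{n-2})$. For $I_0$ we use $G(z)=\mu^{2-n}(G(z/\mu)+\Phi-\Phi_\mu)$, and we get $(e_n+o(1))\Phi_\mu F$.

\emph{The second term.} The derivatives of $\zeta_0(z/\mu)$ are supported in a region of Gaussian area $O(\mu^n)$. There $r^2|\partial_t\zeta_0|\leq CF/\mu^2$ and $r^2|\nabla\zeta_0||\nabla\log\rho|\leq C\mu^{-1/4}$. These terms contribute $O(b\mu^{n-1})$ to $I'$, and $o(b)$ to $I_0'$.

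On the support of $\zeta$ we have $r|H|\leq Cb(1+z)^\delta/z\leq C\mu^{3/4}(1+z)^\delta$. So by Lemma~\ref{lem:rough}, up to errors $O(\mu^{3/4}z^{1-n}(1+z)^2)$,
\begin{gather*}
r^2\partial_tG(z)=\tfrac14z^{2-n},\qquad \mu^{2-n}r^2\partial_tG(z/\mu)=\frac F{4\mu^2}z^{2-n},\\
r^2\nabla G(z)\cdot\nabla\log\rho=-\tfrac14z^{2-n}.
\end{gather*}
Also $\nabla G(z/\mu)=\mu^{n-2}\nabla G(z)$. The constant $c$ therefore appears multiplied by $\int\sigma\zeta z^{2-n}\rho$, and this integral is $O(\mu^{1/10})$. Indeed, for $\mu^{1/2}\leq z\leq\mu^{-1/2}$, Lemma~\ref{lem:rough} shows that each sheet is a graph of slope $O(\mu^{1/5})$ over a plane through $p$. So the contributions of the two sheets cancel up to $O(\mu^{1/10})$, and the remaining region contributes $O(\mu)$. In total the second term is $-\frac14B+o(b)$ for $I_0$, and for $I$ it is
\[
\mu^{n-2}\Big[\Big(\frac F{4\mu^2}-\frac12\Big)B+O(b\mu^{1/10})\Big].
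\]

\emph{The third term.} On the support of $\zeta$, Lemma~\ref{lem:rough} gives $r^2|\mathcal D|\leq C\mu(1+z)^3$. So for $I_0$ this term is $O(b\mu)$. For $I$ it is bounded by
\[
CI\,r^2\int\chi\,(1+|x|/r)|\mathcal D|\rho,
\]
and we need the factor multiplying $I$ to be integrable in $\tau$. For the region $|x|\leq2r$ this follows from \eqref{eq:mon} with $f=1$. The region $|x|\geq2r$ contributes at most
\[
Cr^2+C\sum_{s=2^{-j}r_0\geq r}\alpha(s)^2e^{-s^2/8r^2},
\]
where $\alpha$ now has center $(0,0)$. This is integrable by \eqref{eq:diniT}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
By Propositions~\ref{prop:structure}, \ref{prop:necks} and \ref{prop:nondeg}, only the nondegenerate rates remain. Let $\bar F=b/(2\Phi_\mu)$. By \eqref{eq:slow} and Lemma~\ref{lem:rough}, we have $\bar F(\tau+s)/\bar F(\tau)\to1$ locally uniformly in $s$, and the same holds for $b$ and $\Phi_\mu$. Integrating \eqref{eq:I0}, and using \eqref{eq:BI}, gives $\int_\tau^{\tau+s}F=(s+o(1))\bar F(\tau)$ for each $s>0$. Since $F>0$ and $\mu^2(\tau)=\int_0^\infty F(\tau+s)e^{-s}ds$, we conclude that
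\begin{equation}\label{eq:mub}
\mu^2=(1+o(1))\frac b{2\Phi_\mu},\qquad \int_\tau^{\tau+1}\frac F{\mu^2}\to1.
\end{equation}

Suppose first that $n\geq3$. Define $\tilde\mu$ by $2\Phi^2\tilde\mu^2=I\exp\int_\tau^\infty D$. By \eqref{eq:BI} and \eqref{eq:mub} we have $\tilde\mu/\mu\to1$. Dividing \eqref{eq:I} by $I$ and integrating, we get
\[
\log\tilde\mu^2(\tau+1)-\log\tilde\mu^2(\tau)=-\Big(\frac{e_n}{2\Phi}+o(1)\Big)\tilde\mu(\tau)^{n-2}.
\]
So $\tilde\mu^{2-n}(\tau+1)-\tilde\mu^{2-n}(\tau)\to(n-2)e_n/(4\Phi)$. Hence $\tau\mu^{n-2}\to4\Phi/((n-2)e_n)$, which is the claimed rate.

Now let $n=2$. Put $q=-\log\mu^2$ and $\Lambda=\Phi_\mu+c_0$. Then $4\Lambda=q+k_0$, where $k_0=\log(8\sin\varphi_1)-\gamma$. We have $\Lambda'=\frac14(F/\mu^2-1)$, and $I=\Phi_\mu B+I_0=(\Lambda+o(1))B$. By \eqref{eq:mub}, $F/b=O(\Lambda^{-1}F/\mu^2)$. So \eqref{eq:I} gives
\[
\frac{I'}{I}=\frac{\Lambda'-1/4}{\Lambda}+o(\Lambda^{-2})\Big(1+\frac F{\mu^2}\Big)+D.
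\]
Let $Y=\log(\Lambda/I)-\int_\tau^\infty D$. By \eqref{eq:mub}, $\Lambda$ varies by $o(1)$ over a unit interval, and therefore
\[
Y(\tau+1)-Y(\tau)=\frac1{q+k_0+o(1)}.
\]
Also $Y=-\log b+o(1)=q-\log(q/2)+o(1)$, so that $q=Y+\log(Y/2)+o(1)$. Let
\[
\Psi(Y)=\tfrac12Y^2+Y\log(Y/2)+(k_0-1)Y.
\]
Its derivative is $Y+\log(Y/2)+k_0=q+k_0+o(1)$, and so $\Psi(Y(\tau+1))-\Psi(Y(\tau))=1+o(1/Y)$. This shows first that $Y/\sqrt{2\tau}\to1$, and then that $\Psi(Y)=\tau+o(\sqrt\tau)$. Finally
\[
2\Psi(Y)=\big(Y+\log(Y/2)+k_0-1\big)^2+O(\log^2Y),
\]
which gives $q+k_0-1=\sqrt{2\tau}+o(1)$. In other words
\[
\mu^2=(1+o(1))\,8e^{-1-\gamma}\sin\varphi_1\,e^{-\sqrt{2\tau}},
\]
as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} W.~K. Allard and F.~J. Almgren, Jr. On the radial behavior of minimal surfaces and the uniqueness of their tangent cones. {\em Ann. of Math. (2)}, 113:215--265, 1981.

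\bibitem{CQZ} S.-C. Chang, H.~Qiu, and L.~Zhang. Lawlor neck blow-ups for rational Lagrangian mean curvature flow in $\mathbb C^n$. arXiv:2612.09478.

\bibitem{CY} B.-L. Chen and L.~Yin. Uniqueness and pseudolocality theorems of the mean curvature flow. {\em Comm. Anal. Geom.}, 15:435--490, 2007.

\bibitem{FRS} A.~Figalli, X.~Ros-Oton, and J.~Serra. Generic regularity of free boundaries for the obstacle problem. {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 132:181--292, 2020.

\bibitem{HR} M.~Had\v zi\'c and P.~Rapha\"el. On melting and freezing for the 2d radial Stefan problem. arXiv:1508.02920.

\bibitem{HV} M.~A. Herrero and J.~J.~L. Vel\'azquez. On the melting of ice balls. {\em SIAM J. Math. Anal.}, 28:1--32, 1997.

\bibitem{Hui} G.~Huisken. Asymptotic behavior for singularities of the mean curvature flow. {\em J. Differential Geom.}, 31:285--299, 1990.

\bibitem{INS} T.~Ilmanen, A.~Neves, and F.~Schulze. On short time existence for the planar network flow. {\em J. Differential Geom.}, 111:39--89, 2019.

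\bibitem{Joyce} D.~Joyce. Conjectures on Bridgeland stability for Fukaya categories of Calabi-Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow. {\em EMS Surv. Math. Sci.}, 2:1--62, 2015.

\bibitem{Lawlor} G.~Lawlor. The angle criterion. {\em Invent. Math.}, 95:437--446, 1989.

\bibitem{LW} X.~Li and Z.~Wang. Stationary integral cycles asymptotic to a pair of transverse oriented $n$-planes at infinity. arXiv:2611.14410.

\bibitem{LS} Y.~Li and G.~Sz\'ekelyhidi. Singularity formations in Lagrangian mean curvature flow. arXiv:2410.22172.

\bibitem{LM} J.-L. Lions and B.~Malgrange. Sur l'unicit\'e r\'etrograde dans les probl\`emes mixtes paraboliques. {\em Math. Scand.}, 8:277--286, 1960.

\bibitem{LO} J.~D. Lotay and G.~Oliveira. The mean curvature blows up at nondegenerate neck pinch singularities of Lagrangian mean curvature flow. arXiv:2609.31343.

\bibitem{LSSz} J.~D. Lotay, F.~Schulze, and G.~Sz\'ekelyhidi. Neck pinches along the Lagrangian mean curvature flow of surfaces. arXiv:2208.11054.

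\bibitem{Mon} R.~Monneau. On the number of singularities for the obstacle problem in two dimensions. {\em J. Geom. Anal.}, 13:359--389, 2003.

\bibitem{Neves07} A.~Neves. Singularities of Lagrangian mean curvature flow: zero-Maslov class case. {\em Invent. Math.}, 168:449--484, 2007.

\bibitem{NevesSurvey} A.~Neves. Recent progress on singularities of Lagrangian mean curvature flow. In {\em Surveys in geometric analysis and relativity}, pages 413--438. Int. Press, 2011.

\bibitem{Neves13} A.~Neves. Finite time singularities for Lagrangian mean curvature flow. {\em Ann. of Math. (2)}, 177:1029--1076, 2013.

\bibitem{SS} M.~Stolarski and W.-B. Su. Finite-time singularities of Lagrangian mean curvature flow with quantitatively precise dynamics. arXiv:2607.03152.

\bibitem{STW} W.-B. Su, C.-J. Tsai, and A.~Wood. Infinite-time singularities of the Lagrangian mean curvature flow. arXiv:2401.02228.

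\bibitem{Sz26} G.~Sz\'ekelyhidi. Generic neck pinch singularities along 2D Lagrangian mean curvature flow. arXiv:2602.15771.

\bibitem{Sz26b} G.~Sz\'ekelyhidi. Nondegenerate neck pinches along the mean curvature flow. arXiv:2603.11022.

\bibitem{TY02} R.~P. Thomas and S.-T. Yau. Special Lagrangians, stable bundles and mean curvature flow. {\em Comm. Anal. Geom.}, 10:1075--1113, 2002.

\bibitem{White} B.~White. A local regularity theorem for mean curvature flow. {\em Ann. of Math. (2)}, 161:1487--1519, 2005.

\bibitem{Zhang} C.~Zhang. On melting for the 3D radial Stefan problem. arXiv:2401.17811.

\end{thebibliography}

\end{document}
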